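# Columnar order in random packings of $k\times\dots\times k$ cubes on $\mathbb Z^d$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider packings of $\mathbb Z^d$ by cubes of side $k$, each cube carrying a weight $\lambda$. For all $k,d\ge2$ and all large $\lambda$, we prove that there are exactly $dk^{d-1}$ extremal periodic Gibbs measures and that each has columnar order. This was conjectured by Hadas and Peled, who proved the case $k=d=2$. We also compute the pressure up to $o(1/\lambda)$. The proof replaces reflection positivity, which fails for $k\ge3$, by $\ell^2$ bounds on local transfer operators.

## 1 Introduction

### 1.1 The model

Fix $k,d\ge2$. Points of $\mathbb Z^d$ are called **cells**. A **tile** is a set $T_x=x+\{0,\dots,k-1\}^d$, a **packing** $\sigma$ is a set of disjoint tiles, and a **vacancy** is an uncovered cell. A **Gibbs measure** at fugacity $\lambda$ is a law on packings whose conditional distribution in each finite region is proportional to $\lambda^{\#\text{tiles}}$. It is **periodic** if it is invariant under a full-rank sublattice, and **extremal** if it is tail trivial.

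A **phase** is a pair $q=(i,v)$ with $1\le i\le d$, $v\in\{-k+1,\dots,0\}^d$ and $v_i=0$. There are $dk^{d-1}$ phases. We call $T_x$ a **$q$-tile** if $x_j\equiv v_j \pmod k$ for all $j\ne i$. The $q$-tiles lie in a lattice of disjoint columns of direction $i$, the **$q$-columns**.

### 1.2 Discussion and results

Hadas and Peled [HP] proved that for $k=d=2$ and large $\lambda$ there are exactly four extremal periodic Gibbs measures. They conjectured that in general there are $dk^{d-1}$ [HP, §10.2]. We prove the conjecture.

**Theorem 1.1.** *Let $k,d\ge2$ and $\eta>0$. There are $\lambda_0,C,c>0$ such that for $\lambda>\lambda_0$ and each phase $q=(i,v)$ there is a Gibbs measure $\mu_q$ with the following properties.*

1. *Invariance and extremality: $\mu_q$ is extremal, and is invariant under translation by $e_i$ and by $k\mathbb Z^d$.*
2. *Columnar order: $\big|\mu_q(T_x\in\sigma)-\frac1k\mathbf 1\{T_x\text{ is a }q\text{-tile}\}\big|\le C\lambda^{-c}$ for all $x$.*
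3. *Decay of correlations: if $|f|,|f'|\le1$ depend only on the tiles $T_x$ with $x$ in the finite sets $S,S'$ respectively, then*
$$|\mathrm{Cov}_{\mu_q}(f,f')|\le C\sum_{x\in S}\max_{y\in S'}\exp\Big(-c\frac{|x_i-y_i|}{\lambda^{1+\eta}}-c\max_{j\ne i}\frac{|x_j-y_j|}{\lambda^{\eta}}\Big).$$

**Theorem 1.2.** *For $\lambda>\lambda_0$, every periodic Gibbs measure is a convex combination of the $dk^{d-1}$ measures $\mu_q$.*

Put $\varepsilon=\lambda^{-1/k}$, let $\gamma>1$ solve $\gamma^k=\varepsilon\gamma^{k-1}+1$, and set
$$\alpha=(d-1)\Big[\Big(\frac k{k-1}\Big)^{k-1}-1\Big].$$

**Theorem 1.3.** *The pressure per cell is $k^{-d}\log\lambda+k^{1-d}\log\gamma+\alpha k^{-d}\lambda^{-1}+O(\lambda^{-1-c})$.*

For $k=d=2$, the rates in [HP] are sharper than those in items 2 and 3.

### 1.3 Background and related works

The proof in [HP] uses planar geometry and the chessboard estimate. The latter is unavailable for $k\ge3$. For $d\ge3$ there is a further difficulty: space can be tiled by columns in uncountably many ways, and all of them have the same free energy to order $\varepsilon$.

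The defects we call rods appear in the formal high-fugacity expansions of Ramola–Dhar [RD] and Nath–Kundu–Rajesh [NKR]. Vigneshwar et al. [V+] argued perturbatively that such defects align the columns of $2\times2\times2$ cubes. Using reflection positivity, He [H] recently proved that a related mechanism produces twelve columnar phases in a model of attracting plaquettes. The selection of ground states by their cheapest excitations is a classical idea [BS].

Part II follows the inductive scheme of Pirogov–Sinai theory [PS, Z], which was applied to nematic phases in [DG, JL]. From [HP] we take the notion of rare sets, and the use of disagreement percolation [vdB] for columnar phases.

### 1.4 Proof overview

**Local geometry.** A packing is encoded by the positions modulo $k$ of its tiles along each line. In generic columnar surroundings, a group of at most $k^d$ vacancies either shifts whole columns or forms a rod.

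**Transfer operators.** We bound partition functions by products of $\ell^2$ norms, one for each box of a grid. The top singular vectors of a box correspond to tilings by columns with independent random offsets, and they are separated from the rest by a gap. Rods perturb the norm at order $1/\lambda$, and the perturbation is largest exactly for the $q$-columns. Hence a region belonging to no phase has a cost proportional to its volume.

**Contours.** A Peierls argument also needs to compare different phases in the same region, with errors of surface order. We obtain this by induction on the volume.

### 1.5 Reader's guide

Part I proves the basic estimate, Proposition 2.2. Part II uses only Section 2 and deduces the theorems.

# Part I. The cost of disorder

## 2 Preliminaries

### 2.1 Basic definitions

Put $z=\lambda^{-1/k^d}$ and $\kappa=k^{d-1}$, so that $\varepsilon=z^\kappa$. Weighting tiles by $\lambda$ is equivalent to weighting vacancies by $z$. Distances are in $\ell^\infty$, and "connected" refers to nearest neighbours.

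**Offsets.** A $j$-**line** is a line of cells parallel to $e_j$. Its **offset** at a cell $u$ is $x_j \bmod k$ if $u\in T_x\in\sigma$, and $u_j \bmod k$ if $u$ is vacant. The offset increases by one after each vacancy and is otherwise constant. The $d$ offsets at a covered cell determine its tile.

**Columns.** A **column** is the union of the $\kappa$ lines of one direction through a tile. A **slab** is one layer of a column. A **chain** is a sequence $T_x,T_{x+ke_j},T_{x+2ke_j},\dots$. The cells of $k\mathbb Z^d$ are **roots**. Each tile contains one root, and each column contains one line of its own direction through roots, its **root line**. A slab is **located** at its cell on that line. We often use the following observation.

> **(Staggering)** Suppose two packings cover a segment of a $j$-line, with different $j$-offsets but equal offsets in the other directions at each of its cells. Then all their tiles along the segment lie in one column.

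Indeed, the two tiles at any cell have the same cross-section, and successive tiles overlap like bricks.

**Rods.** A **rod** of length $m\ge2$ consists of a chain of $m$ tiles, whose union is its **hull**, together with $m-1$ disjoint tiles in the hull that avoid its first and last slabs. Its **anchor** is the root of the first tile of the chain. It is a rod of $\sigma$ if these $m-1$ tiles are exactly the tiles of $\sigma$ meeting the hull. **Filling** the rod replaces them by the chain and multiplies the weight by $\lambda$. A hull carries $\binom{m+k-3}{k-2}$ rods, and
$$(d-1)\sum_{m\ge2}\binom{m+k-3}{k-2}k^{1-m}=\alpha.\tag{2.1}$$

**Scales.** Fix a small $\delta>0$, and then take $\lambda$ large. Let $n$ be a multiple of $8$ nearest to $\varepsilon^{-\delta}$, and put
$$M=kn,\qquad r=n/8,\qquad s=\lfloor\sqrt n\rfloor,\qquad K=n^{1/4},\qquad \ell=\varepsilon^{-3/2},$$
$$\rho_m=(400dk^d)^{m+1}M,\qquad \rho=\rho_{k^d},\qquad A=100d\rho .$$
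Let $L$ be a multiple of $A$ nearest to $n^2\lambda$. Exponents in $n^{O(1)}$ do not depend on $\delta$, so such factors are smaller than any prescribed power of $1/z$. A quantity is **negligible**, written $\mathrm{negl}$, if it is $O(\exp(-\varepsilon^{-c}))$.

**Boxes.** Partition $\mathbb Z^d$ into translates of $[0,M/2)^d$, called **cores**. A **box** $Q=y+[0,M)^d$ is a cube concentric with a core. It contains $n^d$ roots, and its **window** is $W(Q)=y+[-M,2M]^d$. The boxes form $2^d$ **grids**, each a partition of $\mathbb Z^d$. A **run** of direction $i$ consists of the $n/2$ root lines of direction $i$ through a row of roots that crosses a core in some direction $j\neq i$.

### 2.2 One-dimensional systems

In a column filled with its own tiles, each vacant slab has weight $\varepsilon$. Across $k$ consecutive heights starting at a multiple of $k$, the offset evolves by the matrix $t=t_0\cdots t_{k-1}$ on $\mathbb Z_k$. Here $t_y$ is the identity plus an entry $\varepsilon$ at $(y,y+1)$. The top eigenvalue of $t$ is $\gamma^k$, and $t=I+\varepsilon S+O(\varepsilon^2)$ with $S$ the cyclic shift. Perturbing the simple eigenvalues of $S$ gives two facts.

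**(a)** For some $h=1+O(\varepsilon)$, the matrix $\tilde t(a,a')=h(a)t(a,a')/h(a')$ has a common left and right unit eigenvector $u=k^{-1/2}+O(\varepsilon)$. By Schur's test, $\|\tilde t\|=\gamma^k$.

**(b)** The other eigenvalues have modulus at most $(1-c\varepsilon)\gamma^k$. The one-dimensional Gibbs measure $\nu$ contains a given tile with probability $1/k+O(\varepsilon)$. In a segment with any boundary conditions, the part at distance at least $\ell/4$ from both ends has density $1+\mathrm{negl}$ with respect to $\nu$.

Let $\nu_q$ be the product of copies of $\nu$ over the $q$-columns. Summing over finite sets $Y$ of non-$q$-tiles, define
$$\mathbb W_q(\mathcal A)=\sum_Y\lambda^{\#Y}\,\nu_q(\sigma\cup Y\text{ is a packing in }\mathcal A).$$

### 2.3 Sound blocks and the basic estimate

Let $q=(i,v)$. The **$q$-blocks** are the rectangles of the grid partition of $\mathbb Z^d$ with side $L$ in direction $i$ and side $A$ in the other directions. For a set $S$ of blocks, $S^{+m}$ is its $m$-neighbourhood in the lattice of blocks, and $\partial S$ is its inner boundary. We write $|S|$ for volume in units of one block, and $\#$ for cardinality.

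A tile $T_x$ is *in* the $q$-block containing the root of $T_{x-v}$. For a $q$-tile this is its own root. With this convention, the following notions for different phases are images of each other under isometries.

- Two tiles are **near** if their corners differ by at most $\ell$ in direction $i$ and at most $A/2$ in the others.
- A **$q$-rod** is a nearness component of the non-$q$-tiles of $\sigma$ that forms a rod of length less than $r$ whose chain consists of $q$-tiles.
- Every other non-$q$-tile is a **$q$-flaw**, and a block containing one is **flawed**.
- A block is **aligned** if, after the $q$-rods are filled, the $q$-columns of some run all have the same offset at some height in the block. The offset of a column is read on its corner line.
- A block is **sound** if it is neither flawed nor aligned. A block $b$ is **$D$-deep** if all blocks of $b^{+D}$ are sound.

Soundness of $b$ depends only on the packing in $b^{+1}$.

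**Lemma 2.1.** *For $q\ne q'$, an unflawed $q$-block and a sound $q'$-block are disjoint.*

*Proof.* Otherwise they share a cube of side $A$. It meets at most $4^d$ rods of each of the two phases, so it contains a window in which every tile is both a $q$-tile and a $q'$-tile. If the two directions agree, the window is empty. If not, all its tiles have the same coordinate modulo $k$ in the direction of $q'$. In both cases the $q'$-block is aligned. ∎

A **layout** consists of:

- finite sets $U_0\subset U$, both unions of cubes $p+[0,k)^d$ with $p$ a root;
- a partition of $\mathbb Z^d\setminus U_0$ into sets $O_q$ at mutual distance at least $A$, one of which, $O_{q_0}$, is cofinite.

A packing is **compatible** with the layout if, for each $q$, it has no $q$-flaw within distance $A/2$ of $O_q$ and no $q$-rod anchored in $O_q$. Put
$$g=\alpha\lambda^{-1}k^{-d}A^{d-1}L=n^{O(1)}.$$

**Proposition 2.2 (basic estimate).** *Fix $D$. There is $c>0$ such that the following holds for large $\lambda$, with $\tau=c\log n$. Given a layout, let $U'$ consist of $U$ and, for each $q$, the cells of $O_q$ within $D+3$ $q$-blocks of $U$. Then*
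$$\mathbb W_{q_0}\big(\text{compatible, and no $D$-deep block of any phase meets }U\big)\le e^{\,g|U_0|-\tau|U|+|U'|}.$$

## 3 Clusters of vacancies

A **state** is a map $a$ from lines to $\mathbb Z_k$. It is **valid** in a rectangle $N$ if it lists the offsets of a packing covering $N$, and we then identify it with this tiling. A failure of validity is always witnessed by two cells within distance $k$.

A column $P$ is a **column of $a$ in $N$** if every tile meeting $P\cap N$ lies in $P$. Shifting the tiles of such a column preserves validity. The state is **regular** in $N$ if it is valid there and has a family of disjoint columns that covers $N$ and contains every chain of $r$ tiles meeting $N$.

The **charge** $\chi(X)$ of a finite set $X$ of cells is the state that counts the cells of $X$ on each line, modulo $k$.

**Clusters.** Start with each vacancy in its own class. In some fixed order, merge two classes $X,X'$ whenever their distance is at most $\rho_m$, where $m=\min\{\max(\#X,\#X'),k^d\}$. The final classes are **clusters**. A cluster is **light** if it has at most $k^d$ cells, and **heavy** otherwise. A light cluster with $m$ cells has diameter at most $k^d\rho_{m-1}$ and is at distance more than $\rho_m$ from all other vacancies. Every cluster is connected by steps of length at most $\rho$.

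For a light cluster $X$, let $N(X)$ be the $\rho_0$-neighbourhood of its bounding rectangle. Let $a^-$ be the offsets with which lines enter the $3\rho_0$-neighbourhood of that rectangle, and let $a^+=a^-+\chi(X)$ be those with which they leave it.

Call $X$ **tame** if $a^-$ is valid in $N(X)$ and $X$ is a union of slabs lying in columns of $a^-$ in $N(X)$, any two of which are equal or disjoint. Otherwise call $X$ **wild**. The reflection $x\mapsto-x$ exchanges the roles of $a^\pm$ and preserves tameness.

**Lemma 3.1.** *Let $X$ be light.*

*(a) If $a^-$ or $a^+$ is valid within distance $k$ of some $x\in X$, then $\#X\ge\kappa$.*

*(b) If $\#X=\kappa$ and $X$ is wild, then $a^-$ or $a^+$ is invalid in the cube of radius $\rho_0+k$ about some $x\in X$.*

*Proof.* (a) By reflection we may consider $a^-$. Let $T_y$ be its tile containing $x$. For each $T_w\in\sigma$ meeting $T_y$, choose $j$ with $w_j<y_j$ if possible. This fails for at most one tile, since such a tile contains the top corner of $T_y$. For that tile choose any $j$ with $w_j\ne y_j$.

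Each $j$-line through $T_w\cap T_y$ has changed its offset before reaching $T_w$, so it contains an earlier cell of $X$. Assign to each covered cell of $T_y$ such a vacancy, and to each vacant cell itself. A vacancy outside $T_y$ lies on at most one line through $T_y$. A vacancy inside $T_y$ is used only for itself and for cells of the exceptional tile on one line. So no vacancy is used more than $k$ times, and $k^d\le k\#X$.

(b) A nonempty set that meets every line in none or at least $k$ cells has at least $k^d$ cells. So some $x\in X$ lies on a line of nonzero charge, say of direction $i$. Suppose both $a^\pm$ are valid in the cube about $x$.

Apply staggering to $a^\pm$ on a stretch of this line that avoids the $i$-coordinates of $X$. We obtain a column whose lines all have the same $a^-$-offset and the same nonzero charge. Hence $X$ has exactly one cell on each line of this column, and all its $i$-coordinates are congruent modulo $k$.

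If a line of another direction meeting the cube had nonzero charge, the same argument would show that the $i$-coordinates of $X$ take all residues. So all such lines have charge zero. The layer of the column through $x$ is therefore vacant, and $X$ is a slab. Staggering now applies across the whole cube, so $X$ is tame. ∎

A rod of $\sigma$ is **lone** if no other vacancy is within distance $\rho$ of its vacancies and, after it is filled, the maximal chain through its hull has fewer than $r$ tiles.

**Lemma 3.2.** *If $X$ is light and $a^-$ or $a^+$ is regular in $N(X)$, then $X$ is tame or is the vacancy set of a lone rod.*

*Proof.* We may assume that $a^-$ is regular, with family of columns $\Pi$. Call a line **rigid** if it is not contained in a member of $\Pi$. Call it **displaced** at a cell if its offset there differs from $a^-$.

A rigid line cannot be displaced along $\rho_0/2$ consecutive covered cells. Such a stretch contains $2M$ consecutive cells whose transversal lines miss $X$. Staggering would then give a chain of $r$ tiles of $a^-$ along a rigid line, contradicting regularity. It follows that the number of vacancies on each rigid line is a multiple of $k$, and that each displaced stretch of it lies between vacancies, within $\rho_0/2$ of $X$.

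If every tile of $\sigma$ meeting $N(X)$ lies in a member of $\Pi$, then $X$ is tame. Otherwise let $T$ be a **misplaced** tile, that is, one lying in no member.

If $u\in T\cap P$ with $P\in\Pi$, then $T$ and $P$ have different ranges in some direction transversal to $P$. The line through $u$ in this direction is rigid and displaced at $u$. So $T$ is covered by displaced rigid lines. There are at least $\kappa$ of them, each has at least $k$ vacancies, and they meet only inside $T$. As $\#X\le k^d$, equality holds throughout, and $X$ lies on these lines. Consequently:

$(*)$ Each cell of $X$ has exactly one coordinate outside the range of $T$, and a non-rigid line through $T$ contains no vacancy.

Far from $X$ no tile is misplaced. So all lines of a given $P\in\Pi$ have the same charge $r_P\in\{0,\dots,k-1\}$. Consider the members of $\Pi$ that meet $X$ or a misplaced tile, and cut them at tile boundaries near the boundary of $N(X)$. The resulting segments have lengths congruent to $r_P$, and they are exactly filled by $X$ and by tiles. Comparing volumes modulo $k^d$ gives $\sum_P r_P\equiv0 \pmod k$.

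Take the first vacancy on a displaced rigid line, and let $P\in\Pi$ contain it. It is the first cell of $P$ on this line, and it begins a gap of fewer than $k$ vacancies. So the next tile meets $P$ and is misplaced. By $(*)$ for that tile, $r_P=0$, although $P$ contains a vacancy. Hence $\kappa\sum_P r_P<k^d$, and all $r_P$ vanish.

Thus $X$ has $k^d$ cells and meets every line in none or at least $k$ cells. By induction on $d$, it is a product of $k$-element sets. By $(*)$, all factors but one are the ranges of $T$, and this holds for every misplaced tile. So $X$ consists of $k$ slabs of one column, and the tiles between them lie in that column. This is a rod. Filling it gives the tiling $a^-$, and its chain lies along a rigid line, so the rod is lone. ∎

## 4 The transfer operator of a box

Fix a box $Q$. We consider only the lines meeting some large finite region, so there are finitely many states. Operators act on $\ell^2$ of this set.

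In a state valid in $W(Q)$, a root line $\xi$ meeting $Q$ is **active** if the tiles along $\xi\cap W(Q)$ form a chain. In other states no line is active. If $\xi$ is active, $S_\xi$ shifts the tiles of its column by one cell. A run through the core of $Q$ is **level** if its lines are active and the tiles along its defining row form a chain. In that case its offsets are all equal.

A **move** is a set of at most $k$ slabs located in $Q$ and lying in active columns, any two equal or disjoint. We require the $m$-th lowest slab of a column to have height congruent to the offset of the column plus $m-1$. The empty move is allowed in every state. A move adds its charge to the state.

A move is **marked** if applying some subset of its slabs gives a state in which a run containing the root line of one of its slabs is level. The weight of a move is $\varepsilon^{\#\text{slabs}}$, multiplied by $K$ if it is marked. Let $\mathsf T_Q(a,a')$ be the total weight of the moves from $a$ to $a'$.

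For any operator $\mathsf T$, put $\tilde{\mathsf T}(a,a')=G(a)\mathsf T(a,a')/G(a')$, where $G(a)=\prod_{\text{lines }\zeta}h(a(\zeta))^{1/\kappa}$. Then
$$\tilde{\mathsf T}_Q=I+\varepsilon n\big(\mathsf H+(K-1)\mathsf H'\big)+O(\varepsilon^2n^{O(1)}),\qquad \mathsf H=\sum_\xi \mathbf 1_{\xi\text{ active}}\,S_\xi,\tag{4.1}$$
where $\mathsf H'$ is the part of $\mathsf H$ that comes from marked moves.

Let $\mathcal P$ be the set of states in which each root of $Q$ lies on exactly one active line. Let $E=E(Q)\subset\mathcal P$ consist of those with no chain of $s$ tiles rooted in $Q$ along an inactive line.

The **orbit** $O\cong\mathbb Z_k^{n^{d-1}}$ of $a\in\mathcal P$ is obtained by shifting the active columns of $a$ in all possible ways. In a uniformly random element of $O$, any $m$ consecutive tiles along one of the other root lines form a chain with probability at most $k^{1-m}$. So $O\setminus E$ is a negligible fraction of $O$.

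Let $u_O$ be the tensor power of $u$ on $O$, restricted to $E$ and normalised. These vectors have disjoint supports. Let $\mathsf P$ be the orthogonal projection onto their span.

### 4.1 A spectral gap

For a unit vector $\psi$, put $\mathcal E(\psi)=n^{d-1}-\langle\psi,\mathsf H\psi\rangle$.

**Lemma 4.1.** *We have $|\langle\psi,\mathsf H'\psi\rangle|\le Cn^{-1/2}\mathcal E(\psi)+\mathrm{negl}$. If $\mathsf P\psi=0$, then $\mathcal E(\psi)\ge n^{-O(1)}$.*

*Proof.* Write $\mathbb E$ for expectation under $\pi=\psi^2$. Let $\mathcal X$ be the expected number of roots of $Q$ that do not lie on exactly one active line. Let
$$\mathcal D=\tfrac12\sum_\xi\sum_{a:\ \xi\text{ active}}\big(\psi(a)-\psi(S_\xi a)\big)^2 .$$
We first show that
$$\mathcal X\le6n\mathcal E+\mathrm{negl},\qquad \mathcal D\le C\mathcal E+\mathrm{negl}.\tag{4.2}$$
The second bound follows from the first, because $\mathcal D=\mathbb E\,\#\{\text{active lines}\}-\langle\psi,\mathsf H\psi\rangle\le\mathcal E+d\mathcal X/n$. For the first we may assume $\psi>0$, since $\mathcal E(|\psi|)\le\mathcal E(\psi)$. Define
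$$x_\xi(a)=\mathbf 1_{\xi\text{ active}}\sum_\pm\frac{\psi(a)\psi(S_\xi^{\pm1}a)}{\psi(a)^2+\psi(S_\xi^{\pm1}a)^2}\in[0,1],\qquad w(p)=\prod_{\xi\ni p}(1-x_\xi).$$
Then $\langle\psi,\mathsf H\psi\rangle=\mathbb E\sum_\xi x_\xi$ and $x_\xi(a)\psi(a)\le\sum_\pm\psi(S_\xi^{\pm1}a)$. Put
$$\mathcal W=\mathbb E\sum_pw(p),\qquad \mathcal V=\mathbb E\sum_{(\xi,\xi')}x_\xi^2\,\mathbf 1_{\xi'\text{ active}},$$
where $p$ ranges over the roots of $Q$ and $(\xi,\xi')$ over ordered pairs of crossing lines. Bonferroni's inequality at each root gives
$$n\mathcal E\ge\mathcal W-\mathcal V/2.\tag{4.3}$$

Fix $\xi'$. In a valid state, it is active exactly when, for each transversal direction, the root lines of that direction crossing it in $W(Q)$ have equal offsets. For $j\le n/16d$, let $B_j$ be the set of valid states in which exactly $j$ of these crossing lines differ from the majority offset of their direction. Put $\pi_j=\pi(B_j)$.

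Shifting an active majority line maps $B_j$ into $B_{j+1}$. A state of $B_{j+1}$ arises in this way from at most $2(j+1)$ choices of line and sign. Summing over the majority lines that cross $\xi'$ in $Q$, Cauchy–Schwarz gives
$$\mathbb E\Big[\mathbf 1_{B_j}\sum x_\xi\Big]\le2\sqrt{dn(j+1)\pi_j\pi_{j+1}}\le\tfrac n4\pi_j+4d(j+1)\pi_{j+1}.$$
For $j\ge1$ the line $\xi'$ is inactive on $B_j$, so there $\sum_{p\in\xi'}w(p)\ge n-j-\sum x_\xi$. Hence, for $1\le j\le n/16d-1$,
$$\pi_j\le\frac2n\,\mathbb E\Big[\mathbf 1_{B_j}\sum_{p\in\xi'}w(p)\Big]+\frac12\pi_{j+1}.\tag{4.4}$$
Iterating gives $\pi_1\le\frac2n\mathbb E\sum_{p\in\xi'}w(p)+\mathrm{negl}$. The contribution of $\xi'$ to $\mathcal V$ is at most $4\pi_1$. Therefore $\mathcal V\le8d\mathcal W/n+\mathrm{negl}$, and (4.3) gives $\mathcal W\le2n\mathcal E+\mathrm{negl}$.

A root on no active line has $w(p)=1$. At a root on two or more active lines, either $w(p)\ge1/2$ or some $x_\xi\ge1/2d$. So $\mathcal X\le2\mathcal W+4d^2\mathcal V$, which proves (4.2).

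*Marked moves.* Fix a run, and let $\mathcal D'$ be the part of $\mathcal D$ coming from its lines. Now let $B_j$ be the set of states in which all its lines are active and exactly $j$ of them differ from the majority offset. Repeat the derivation of (4.4), this time from $j=0$, with $\sum_{\xi\in\text{run}}(1-x_\xi)$ in place of $\sum w(p)$. This gives $\pi(B_0\cup B_1)\le C\mathcal D'/n+\mathrm{negl}$.

By Cauchy–Schwarz, the run contributes at most $C\sqrt n\,\pi(B_0\cup B_1)$ to $|\langle\psi,\mathsf H'\psi\rangle|$. Each line lies in at most $d$ runs, so the first claim follows from (4.2).

*The gap.* The sets $O\cap\mathcal P$ partition $\mathcal P$. Let $\psi_O$ be the restriction of $\psi$ to $O\cap\mathcal P$, extended by zero to $O$. If $\mathsf P\psi=0$, then $\psi_O$ is orthogonal to $u_O$, which is within $o(1)$ of the constant unit vector on $O$. The Poincaré inequality on $\mathbb Z_k^{n^{d-1}}$ then bounds $\|\psi_O\|^2$ by a constant times the Dirichlet form of $\psi_O$.

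These forms sum to at most $2\mathcal D+n^{O(1)}\pi(\mathcal P^c)$, and $\pi(\mathcal P^c)\le\mathcal X$. So (4.2) gives $1\le n^{O(1)}\mathcal E+\mathrm{negl}$. ∎

### 4.2 The norm to order $1/\lambda$

Put $\Theta=\gamma^{kn^d}$.

**Proposition 4.2.** *Let $0\le\Phi\le n^{O(1)}$ be a function of the state, and let $f=\lambda^{-1}\Phi+\varepsilon z^{1/4}\mathbf 1_{E^c}$. Then*
$$\|e^f\,\tilde{\mathsf T}_Q\|\le\Theta\exp\Big(\lambda^{-1}\max_O\langle u_O,\Phi u_O\rangle+\varepsilon^{k+1}n^{O(1)}\Big).$$

*Proof.* A state within $k$ shifts of $E\cap O$ has the same active lines as the states of $E\cap O$, and has no level run. So the moves into and out of $E\cap O$ are unmarked. They are exactly the terms with at most $k$ slabs in the tensor power of $t^n$ on $O$.

By fact (a), both $\tilde{\mathsf T}_Q$ and its adjoint map $u_O$ to $\Theta u_O$, up to an error of norm $\varepsilon^{k+1}n^{O(1)}$. The errors for different orbits have disjoint supports. Hence
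$$\tilde{\mathsf T}_Q=\Theta\mathsf P+(1-\mathsf P)\tilde{\mathsf T}_Q(1-\mathsf P)+O(\varepsilon^{k+1}n^{O(1)}).$$
Since $\Theta=1+\varepsilon n^d+O(\varepsilon^2n^{O(1)})$, formula (4.1) and Lemma 4.1 bound the norm of the middle term by $\Theta(1-2\vartheta)$, where $\vartheta=\varepsilon n^{-O(1)}$.

The factor $\exp(\varepsilon z^{1/4}\mathbf 1_{E^c})$ commutes with $\mathsf P$ and fixes its range. After multiplying by it, the same decomposition holds with $\Theta(1-\vartheta)$.

For a unit vector $\psi$, let $\varphi=e^{\Phi/\lambda}\psi$ and $y=\|(1-\mathsf P)\varphi\|$. Up to the stated error, $\Theta^{-2}\|(e^f\tilde{\mathsf T}_Q)^*\psi\|^2$ is at most
$$\|\varphi\|^2-\vartheta y^2\le1+2\lambda^{-1}\max_O\langle u_O,\Phi u_O\rangle+\lambda^{-1}n^{O(1)}(y+\lambda^{-1})-\vartheta y^2.$$
The last two terms sum to at most $\varepsilon^{2k-1}n^{O(1)}$, and $2k-1\ge k+1$. ∎

## 5 Proof of the basic estimate

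We work in the union of the $q_0$-column segments through a very large cube. Put $R=3(D+10)A$. A box is **inner** if it is within distance $R$ of $U'$, **relevant** if it is within $2R$, and **remote** otherwise.

### 5.1 Removing the lone rods

In a compatible packing, a lone rod within distance $A/4$ of $O_q$ is a $q$-rod. To see this, suppose first that all tiles within distance $M$ of it were $q$-tiles. Then it would point along a $q$-column, and its chain would be long. So some nearby tile belongs to a $q$-rod, whose $k^d$ vacancies must be those of the lone rod. In particular, all lone rods are anchored in $U_0$.

Filling all lone rods gives a packing $\sigma^\circ$ with no lone rod. Let $\mathcal N(\sigma^\circ)$ be the number of lone rods anchored in $U_0$ that can be created in $\sigma^\circ$. Order the rods in some fixed way. Call a lone rod of $\sigma$ **close** if it is near an earlier one, for some direction $i$. For each $\sigma^\circ$,
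$$\sum_{\sigma\mapsto\sigma^\circ}\lambda^{-\#\text{lone}}K^{\#\text{close}}\le\exp\big((1+\varepsilon^{1/3})\lambda^{-1}\mathcal N(\sigma^\circ)\big).\tag{5.1}$$
Indeed, attaching each close rod to an earlier near one gives a forest. A rod is near at most $\ell n^{O(1)}$ others, and $K\ell n^{O(1)}/\lambda\le\varepsilon^{0.4}$. So the trees growing from a given rod have total weight at most $(1+\varepsilon^{1/3})/\lambda$.

### 5.2 Processing the vacancies

Form the clusters of $\sigma^\circ$. The vacancies of heavy or wild clusters that come within $3R$ of $U'$ are called **junk**. Every other cluster is a union of slabs. Wild clusters lie within $\rho$ of $U_0$, since farther away all tiles belong to the local phase.

Fix a grid, and order its boxes by the sum of the coordinates of their centres. We **process** each vacancy in one box, as follows.

- A slab that is not junk is processed in the box where it is located.
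- A cell of a heavy junk cluster is processed in the box containing it.
- A wild cluster $X$ is processed whole, in a **key** box. If $\#X\ne\kappa$, the key is a box meeting $X$. If $\#X=\kappa$, Lemma 3.1(b) provides a key within $2\rho_0$ of $X$ in whose window $a^-$ or $a^+$ is invalid.

Start from the offsets with which lines enter the region, and add the charges box by box, junk first within each box. Let $a_Q$ be the state just before the slabs of $Q$ are added. The order has the following property.

> **(Order)** Let a vacancy $x$ be processed within distance $m$ of itself, and let $y$ be a cell on a line through $x$ that is within distance $m$ of $Q$. If $|x-y|>2d(m+M)$, then $x$ is processed before $Q$ exactly when it precedes $y$ on the line.

Together with the separation of clusters, this has two consequences.

First, at every box within $2\rho_0$ of a light cluster $X$, the current state on the lines through the window and through $N(X)$ is $a^-$ plus the charge of the part of $X$ already processed. So the slabs processed in a relevant box form a move. The slabs processed in a remote box $Q\subset O_q$ form a term of $t^n$ in each $q$-column.

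Second, call a relevant box **quiet** if no junk lies within $\rho$ of it. For a quiet box, $a_Q$ is valid in $W(Q)$. There $\sigma^\circ$ is obtained from $a_Q$ by refilling at most $k$ disjoint columns of $a_Q$, which contain all the vacancies in $W(Q)$.

Call $Q$ **steady** if it is quiet and $a_Q\in E(Q)$. For a root $p$ of a steady box $Q$, let $P_Q(p)$ be the active column through $p$. Put $P(p)=P_Q(p)$ when $p$ is in the core of $Q$. Let $W^+(Q)$ be the $\rho$-neighbourhood of $Q$.

**Lemma 5.1.** *(a) If $Q$ and the box whose core contains $p$ are steady, and $p$ is within $M/8$ of the core of $Q$, then $P_Q(p)=P(p)$.*

*(b) If all boxes of all grids within distance $A$ of $Q$ are steady, then $a_Q$ is regular in $W^+(Q)$.*

*Proof.* Suppose two valid states differ by the charges of boundedly many slabs. Along any line, their transversal offsets then differ at only boundedly many cells. So a chain of $r$ tiles in one state yields a chain of $s$ tiles in the same column in the other. Applying this to the two boxes in (a), the definition of $E$ gives the claim.

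For (b), part (a) shows that $P(p')=P(p)$ when $p'$ is the next root along $P(p)$. It also shows that nearby columns $P(p)$ belong to a single tiling. So they form a disjoint family covering the $A/2$-neighbourhood of $Q$, and every slab there lies in one of them.

Let $Q'$ be a box meeting $W^+(Q)$. By (Order), on the lines through $W(Q')$ the states $a_Q$ and $a_{Q'}$ differ by shifts of columns of this family. The number of shifts is bounded, because clusters are $\rho_0$-separated. So $a_Q$ is valid in $W^+(Q)$ and has these columns. By the first paragraph, every chain of $r$ tiles lies in one of them. ∎

### 5.3 Rods favour the lattices of columns

A state $a\in E(Q)$ has a **fault** at a root $p$ of the core if, for some direction $j$ transversal to the active column at $p$, the active column at $p+ke_j$ is not its translate. Call $a$ **faulty** if it has a fault at a root in $U_0$. This depends only on the orbit of $a$.

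A steady box has no fault at a root of $O_q$. Indeed, in such a box each $q$-column is interrupted by only boundedly many vacancies and by at most one rod. It therefore contains a chain of $s$ tiles of $a_Q$, and is active.

For $a$ valid in $W(Q)$, let $\phi_Q(a)$ count the rods whose anchor lies in the core and in $U_0$, and whose chain is part of a maximal chain of $a$ with fewer than $r$ tiles. Put $\phi_Q=0$ for other states. Around a place where a lone rod can be created there are no vacancies, so (Order) shows that $a_Q$ agrees there with $\sigma^\circ$. Hence $\mathcal N(\sigma^\circ)\le\sum_Q\phi_Q(a_Q)$, the sum being over all grids. Set
$$\Phi_Q=(1+\varepsilon^{1/3})\phi_Q+\tfrac1{4k}\mathbf 1_{\text{faulty}}.$$
If $m_Q$ is the number of roots of $U_0$ in the core, then for every orbit
$$\langle u_O,\Phi_Qu_O\rangle\le\alpha m_Q+\varepsilon^{1/3}n^{O(1)}.\tag{5.2}$$

To prove this, replace $u_O^2$ by the uniform measure, at a cost of $\varepsilon n^{O(1)}$. No rod along an active line is counted. In each of the other $d-1$ directions, $m$ consecutive tiles form a chain with probability at most $k^{1-m}$. By (2.1), the mean of $\phi_Q$ is at most $\alpha m_Q$.

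At a fault, the probability for $m=2$ drops from $1/k$ to $0$ if the two columns are parallel, and to at most $k^{-2}$ if they are not. The mean therefore drops by at least $1/2k$, which pays for the indicator.

### 5.4 Multiplying the norms

Put $\theta=1/(4k^d)$. For an inner box $Q$, divide the states into three classes: $\mathsf R$ (regular in $W^+(Q)$), $\mathsf I$ (invalid in $W(Q)$), and $\mathsf V$ (the rest).

Let $\mathsf J_Q$ be the diagonal operator with entries $1$, $1-\varepsilon z^{1/3}$ and $1/2$ on $\mathsf R$, $\mathsf V$ and $\mathsf I$ respectively, plus the following transitions. For each nonempty set $X$ of at most $k^d$ cells of $W^+(Q)$, add $a\to a+\chi(X)$ with weight $z^{(1-\theta)\#X}$, provided that:

- neither state is in $\mathsf R$;
- if $\#X=\kappa$, at least one state is in $\mathsf I$;
- if $\#X<\kappa$, both states are in $\mathsf I$.

Since $\sigma^\circ$ has no lone rod, Lemmas 3.1 and 3.2 show that each wild cluster gives such a transition at its key. Distinct wild clusters have distinct keys.

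The added transitions have norm at most $\varepsilon z^{1/2}$ from $\mathsf V$ to $\mathsf V$, at most $\varepsilon^{0.9}$ between $\mathsf V$ and $\mathsf I$, and at most $1/4$ from $\mathsf I$ to $\mathsf I$. Both $\varepsilon z^{1/2}$ and $\varepsilon^{1.8}$ are $o(\varepsilon z^{1/3})$, so
$$\|\tilde{\mathsf J}_Q\|\le1.$$

Fix the heavy junk. Multiply the following operators, in the order of the boxes of the grid.

- In every box, the permutation that adds the charge of its heavy junk.
- In an inner box, $\mathsf J_Q$.
- In a relevant box, $e^{f_Q}\mathsf T_Q$, where $f_Q=2^d\lambda^{-1}\Phi_Q+\varepsilon z^{1/4}\mathbf 1_{E^c}$.
- In a remote box $Q\subset O_q$, the product over its $q$-columns of the operator that acts as $t^n$ when the lines of the column have equal offsets, and as the identity otherwise. After conjugation by $G$, this has norm $\Theta$.

Boxes cut by the boundary of the region are treated like remote boxes, with the corresponding power of $\gamma$.

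A packing is determined by its vacancies and entering offsets, so distinct packings $\sigma^\circ$ give distinct terms of the product. After conjugation by $G$, the boundary weights of $\nu_{q_0}$ are tensor powers of $u$, which are unit vectors. The normalisation of $\nu_{q_0}$ cancels all the factors $\Theta$. The term of $\sigma^\circ$ is at least $\mathbb W_{q_0}(\sigma^\circ)e^{\mathcal R}$, where
$$\mathcal R=\sum_Qf_Q(a_Q)+\#\text{marked}\cdot\log K+\#\text{junk}\cdot\theta\log\tfrac1z-2\varepsilon z^{1/3}\,\#\{Q:a_Q\in\mathsf V\}-\#\{Q:a_Q\in\mathsf I\}.$$
The last two counts are over inner boxes.

Each cell of heavy junk carries a weight $z^{1-\theta}$, and a factor of at most $2$ from the conjugation. The heavy clusters through a given cell therefore have total weight at most
$$\sum_{m>k^d}\big(n^{O(1)}z^{1-\theta}\big)^m\le\lambda^{-1}z^{1/2}n^{O(1)}.$$
Sum over the heavy junk, and apply Proposition 4.2 and (5.2). A block has $\lambda n^{O(1)}$ cells, so all the error terms together are at most $|U'|$. We obtain
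$$\sum_{\sigma^\circ}\mathbb W_{q_0}(\sigma^\circ)e^{\mathcal R}\le\exp\Big(2^d\alpha\lambda^{-1}\sum_{Q\in\text{grid}}m_Q+|U'|\Big).$$

By Hölder's inequality, the same holds with both exponents averaged over the $2^d$ grids. The exponent on the right then becomes $g|U_0|+|U'|$.

It remains to absorb the negative terms of $\mathcal R$. A box with $a_Q\in\mathsf I$ is not quiet, so there are at most $C\#\text{junk}$ of them. By Lemma 5.1(b), the number of inner boxes with $a_Q\in\mathsf V$ is at most $C\#\text{junk}+C\#\{Q\text{ relevant}:a_Q\notin E(Q)\}$. Since $z^{1/3}\ll z^{1/4}$, both terms are absorbed. Combining with (5.1) gives
$$\sum_{\sigma\text{ compatible}}\mathbb W_{q_0}(\sigma)\exp\big(c\lambda^{-1}N_1+cN_2\log n\big)\le e^{\,g|U_0|+|U'|}.\tag{5.3}$$
Here $N_1$ counts the relevant boxes whose state is faulty or outside $E$, and $N_2$ counts junk cells, marked moves and close rods. All grids are included.

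### 5.5 Conclusion

Suppose that no $D$-deep block meets $U$. We show that
$$|U|\le C(A/L)N_1+CN_2.\tag{5.4}$$
Since $L/(\lambda A)\ge cn$, the bounds (5.3) and (5.4) prove Proposition 2.2.

Let $x\in U$. The cells within distance $R$ of an unsteady or faulty box are accounted for by the right side of (5.4), so suppose there is no such box near $x$. By Lemma 5.1(a) and the absence of faults, all columns $P(p)$ within $R/2$ of $x$ are $q$-columns for one phase $q=(i,v)$. It suffices to find junk, a marked move or a close rod within $D+3$ $q$-blocks of $x$.

Take a box at the height of $x$ whose core is within distance $(D+2)A$ of $x$. Its **stack** consists of its translates by multiples of $Me_i$. Its **bundle** consists of the $q$-columns through the roots of its core. Call a state **good** if the $i$-offsets are constant on each column of the bundle and nonconstant on each of its runs. The state of the initial box is good.

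Suppose a good state is valid in the window of a box of the stack. Each transversal line through the bundle crosses two adjacent columns with different $i$-offsets. There is a tile boundary between them, which fixes the offset of that line. So all tiles meeting the bundle are $q$-tiles, and no transversal column of the state meets the bundle.

Now follow the stack in both directions, as long as its boxes are quiet and their moves are unmarked. By (Order), the $i$-offsets of the bundle change only through these moves. By the previous paragraph, the moves shift whole columns of the bundle. Being unmarked, they never make a run constant. So all intermediate states are good, and $\sigma^\circ$ has only $q$-tiles and no aligned run in this part of the bundle.

The boxes visited within $D+2$ blocks of $x$ are inner. Indeed, as in Lemma 2.1, such a bundle cannot penetrate farther than $2M$ into a set $O_{q'}$ with $q'\ne q$.

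If no stack is stopped within $D+2$ blocks of $x$, then all non-$q$-tiles of $\sigma$ there belong to lone rods whose chains consist of $q$-tiles. If none of these rods is close, they are $q$-rods, and the block of $x$ is $D$-deep. This is excluded, so (5.4) follows. ∎

# Part II. Characterization of the periodic Gibbs measures

## 6 Contours

The **fill** of a finite set is the complement of the infinite component of its complement. Fills of disjoint connected sets are nested or disjoint. We use the fact that the inner boundary of a finite connected set with connected complement is connected by steps of $\ell^\infty$-length one [DP, T].

An **environment** of phase $q$ is a pair $\omega=(\Lambda,\Delta)$ of finite sets of $q$-blocks such that $\Lambda^c$ is connected and $\Lambda^{+2}\subset\Delta$. It **allows** the packings with no $q$-flaw outside $\Lambda$ and no $q$-rod anchored outside $\Delta$. Let $Z(\omega)$ be their total $\mathbb W_q$-weight, and let $\mu_\omega$ be the normalised measure.

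**Proposition 6.1.** *For each $N$ there are $g_1=g+O(1)$ and $g_2\in[0,1]$ such that, for all phases and all environments with $|\Lambda|\le N$,*
$$\log Z(\Lambda,\Delta)=g_1|\Delta|+g_2|\Lambda|+O(|\partial\Delta|+|\partial\Lambda|).$$
*The implied constants do not depend on $N$ or $\lambda$.*

We prove this by induction on $N$, in this section and the next.

### 6.1 Freezing and screening

To **freeze** a block is to forbid $q$-rods anchored in it.

**Lemma 6.2.** *Let $\mathcal A$ be a set of packings that agree outside a finite region and have no $q$-flaw in $b^{+2}$. Suppose $\mathcal A$ is preserved by changing the $q$-tiles in $b^{+1}$, by filling $q$-rods anchored in $b^{+1}$, and by creating $q$-rods anchored in $b$. Then freezing $b$ divides the weight of $\mathcal A$ by $e^{g+O(1)}$. This ratio is the mean, over the frozen packings, of a function $f_b\le e^{g+1}$ that depends only on the packing in $b^{+2}$.*

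*Proof.* Condition on the $q$-tiles outside $b^{+1}$, and on all non-$q$-tiles except those of the $q$-rods anchored in $b$. Let $f_b$ be the resulting ratio of weights.

Adding a $q$-rod of length $m$ contributes $\lambda^{m-1}$ times the probability that $m$ tile positions in distinct columns are vacant. All other obstacles in these columns are at least $\ell/2$ away. By fact (b), the contribution is $\lambda^{-1}(1/k+O(\varepsilon))^m$. By (2.1), these activities sum to $g+o(1)$, so $f_b\le e^{g+1}$.

The rods near any given rod have total activity at most $\ell n^{O(1)}/\lambda\le\varepsilon^{0.4}$. Hence $f_b\ge e^{g-1}$ whenever only $n^{O(1)}$ $q$-rods are anchored in $b^{+1}$. This has probability at least $1/2$, because filling shows that each $q$-rod is present with probability at most $1/\lambda$. ∎

Frozen blocks screen their interior. Let $\Delta$ be finite, and let $\Delta^{+1}\setminus\Delta$ be frozen and unflawed. Fix the packing outside $\Delta^{+1}$, including the rods anchored there. In each $q$-column, the cells within distance $M$ of $\Delta$ are at least $L/2$ away from every fixed tile. So fact (b) gives:

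> **(Screening)** The weight of an event concerning the packing within distance $M$ of $\Delta$, divided by the weight of the fillings that use only $q$-tiles, equals its $\mathbb W_q$-weight (with no non-$q$-tiles elsewhere) times $e^{O(|\partial\Delta|)}$.

### 6.2 The Peierls estimate

Fix $D\ge10$. A **contour** of phase $q$ is a pair $F\subset H$ of finite sets of $q$-blocks with $F^c$ connected. Its **support** is $\Gamma=\partial F\cup(H\setminus F)$. It **occurs** if all blocks of $\Gamma$ are unsound, those of $H\setminus F$ are unflawed, and those of $H^{+3D}\setminus H$ are sound.

Suppose the contour occurs. For each phase, consider the connected components of $D$-deep blocks that meet $H^{+D}$. They lie in $F$, together with their $D$-neighbourhoods. For the phase $q$ this holds because $\Gamma$ is unsound, and for the other phases it follows from Lemma 2.1.

The maximal fills of these components are the **islands** $I$, each with its phase $q_I$. Put $U=H^{+D}\setminus\bigcup I$. No $D$-deep block meets $U$. Moreover, $U$ contains $H^{+D}\setminus F$ and every block adjacent to an island. Hence
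$$|\Gamma|+\sum_I|\partial I|\le C|U|.\tag{6.1}$$

**Lemma 6.3.** *Assume Proposition 6.1 for $N-1$. Let $|F|\le N$, and let $\mu$ be a Gibbs measure, or a measure $\mu_\omega$ of phase $q$ with $F\subset\Lambda$. Given the packing outside $H^{+2D}$, the probability that the contour occurs with $|U|\ge m$ is at most $e^{-c\tau\max(m,|\Gamma|)}$.*

*Proof.* For a Gibbs measure, read $\Lambda=\Delta=\mathbb Z^d$. Fix the system of islands. Call the sets $I^{+3}$, and the complement of $H^{+D-3}$, the **zones** of their respective phases. We enlarge the event by keeping only the following conditions.

1. The constraints of $\omega$ hold at the blocks outside $F^{+1}$.
2. The blocks of each $(\partial I)^{+4}$, and those of $H^{+D+4}\setminus H^{+D-4}$, are unflawed for their phase.
3. Outside the zones, the packing agrees with some packing in which the contour occurs with these islands.

We compare this event with the following set of allowed packings. They satisfy the same conditions outside $H^{+D}$, and inside $H^{+D}$ they are allowed by the environment
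$$\omega_0=(\Lambda_0,\Delta_0)=\big(F\setminus(\partial F)^{+4},\ H^{+D}\cap\Delta\big).$$
In both sets, freeze those blocks of $H^{+D+1}\setminus H^{+D}$ that lie in $\Delta$. By Lemma 6.2, this changes the ratio of the two weights by a factor $e^{O(|\Gamma|)}$.

For an island $I$, let $\Delta_I=\{b:b^{+1}\subset I\}$ and $\Lambda_I=I\setminus(\partial I)^{+4}$. Freeze $I\setminus\Delta_I$, and then use screening to replace the content of $\Delta_I$ by $q_I$-tiles. This extracts a factor of at most
$$Z(\Lambda_I,\Delta_I)\,e^{\,g|I\setminus\Delta_I|+O(|\partial I|)}.$$
Zones of different phases are disjoint and far apart by Lemma 2.1, so these operations do not interfere with each other. Finally, apply screening to $H^{+D}$ in both sets.

The packings that remain in the first set are compatible with the layout in which $U_0=U\cap\Delta$, each island has its own phase, and everything else has phase $q$.

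We claim that in these packings no $(D+1)$-deep block meets $U$. Let $b$ be a $q'$-block meeting $U$. If $b^{+D+1}$ meets a zone of another phase, the claim follows from Lemma 2.1, because that zone is now unflawed.

Otherwise, take a block $b'\in b^{+D}$ that is unsound in the packing of condition 3. It is more than $D$ blocks away from the boundary of each $q'$-island, so it lies outside these islands, as $b$ does. If $q'=q$, it also lies in $H$. Thus $b'^{+1}$ meets no zone, and $b'$ is still unsound. This proves the claim.

We have $|U'|\le C|U|$ by (6.1). So Proposition 2.2 bounds the probability of this system of islands by
$$\frac{\prod_IZ(\Lambda_I,\Delta_I)\,e^{\,g|I\setminus\Delta_I|}}{Z(\Lambda_0,\Delta_0)}\;e^{\,g|U_0|-\tau|U|+O(|U|)}.$$
The sets $\Lambda_I$ and $\Lambda_0$ have fewer than $N$ blocks, so Proposition 6.1 applies to them. Also
$$|\Delta_0|=|U_0|+\sum_I|I|,\qquad \sum_I|\Lambda_I|\le|F|\le|\Lambda_0|+C|\Gamma|.$$
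The volume terms therefore cancel, and the bound is at most $e^{-\tau|U|/2}$.

It remains to sum over the systems of islands. At most $C^m$ possible islands with $|\partial I|=m$ contain a given cell. So for a large constant $C'$, we have $\sum_{I\ni x}e^{-C'|\partial I|}\le1/2$ for every $x$.

Let $\mathcal T$ be any translate of $\{x\in A\mathbb Z^d:\sum_jx_j\in L\mathbb Z\}$. It meets each block of each phase exactly once. Scan $\mathcal T\cap H^{+D}$, and at each point not yet covered, either name its island or declare that it lies in $U$. This determines the system, so
$$\sum_{\text{systems}}2^{-\#(\mathcal T\cap U)}\prod_Ie^{-C'|\partial I|}\le1.$$
The mean of $\#(\mathcal T\cap U)$ over the translates is $|U|$. Jensen's inequality and (6.1) now give $\sum_{\text{systems}}e^{-C|U|}\le1$, and the lemma follows. ∎

## 7 Disagreement percolation

### 7.1 Flaws are enclosed by a rare set

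As in [HP], a random set $B$ is **$p$-rare** if $\mathbb P(S\subset B)\le p^{\#S}$ for all finite $S$. A union of $m$ such sets is $mp^{1/m}$-rare [HP, Lemma 6.5]. Below, **rare** means $n^{-c}$-rare for some $c>0$. This property is preserved by bounded unions and by passing to bounded neighbourhoods.

A **$q$-shell** is a finite set $I$ of $q$-blocks such that $I^c$ is connected and $(\partial I)^{+90}$ is sound. Let $\mathcal S_q$ be the event that every finite set lies in some $q$-shell. It is a tail event.

In this section we consider two kinds of measures of phase $q$:

- measures $\mu_\omega$ with $|\Lambda|\le N$, assuming Proposition 6.1 for $N-1$ (no assumption is needed for $N=0$, as there are then no flaws);
- Gibbs measures carried by $\mathcal S_q$, once Proposition 6.1 is known for all $N$.

Let $F_\sigma$ be the union of the fills of all finite sets of flawed blocks. Split $F_\sigma\cup\{\text{unsound blocks}\}$ into classes $H$ connected by steps of length at most $60$. A finite class gives an occurring contour $(F_\sigma\cap H,H)$ with $D=10$, whose support is connected by such steps. Since $F$ is the fill of $\partial F$, at most $C^m$ such contours with $|\Gamma|=m$ have a given block in $H$.

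All classes are almost surely finite. For $\mu_\omega$, the aligned blocks outside $\Delta^{+2}$ form a rare set, by fact (b). On $\mathcal S_q$, each class is an increasing union of classes formed inside shells. These give occurring contours, so Lemma 6.3 and the Borel–Cantelli lemma apply.

Distinct classes are far enough apart for Lemma 6.3 to be applied to them one after another. Summing over families of contours, we find that the union of their supports is rare, and that
$$\mathbb P(b\text{ is flawed})\le n^{-c}.\tag{7.1}$$

### 7.2 Coupling

Let $\sigma,\sigma'$ be independent samples from two such measures. Form a graph whose vertices are the tiles of $\sigma\triangle\sigma'$ and all non-$q$-tiles of $\sigma\cup\sigma'$. Join two tiles if they overlap, or if they are near and neither is a $q$-tile.

**Lemma 7.1.** *The probability that some component of this graph meets $b$ and leaves $b^{+m}$ is at most $Ce^{-m}$.*

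*Proof.* Call a block $b'$ **open** if $b'^{+3}$ contains one of the following:

1. a flaw of $\sigma$ or $\sigma'$;
2. two $q$-rods, from the same or different samples, whose heights differ by at most $10\ell$;
3. a stretch of length $\ell/3$ of a $q$-column that meets no non-$q$-tile of either sample and contains no common tile.

The blocks that are open for the second reason form a rare set. Indeed, by filling, any $j$ given $q$-rods are all present with probability at most $\lambda^{-j}$, and there are only $\lambda\ell n^{O(1)}$ relevant pairs per block. The blocks that are open for the third reason also form a rare set. Given the non-$q$-tiles, each piece of length $C/\varepsilon$ of such a stretch contains a common tile with conditional probability at least $c$.

A component that meets a block which is not open contains at most one rod. It is cut off by common tiles within distance $3\ell$. So a long component gives a path of open blocks.

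Let $B$ be the $5$-neighbourhood of the union of all contour supports in both samples and all blocks open for reasons 2 or 3. Then $B$ is rare. The $1$-neighbourhood of the path is connected and is covered by fills of components of $B$, so it lies in the fill of a single component. That component surrounds $b$ and has at least $m$ blocks. A union bound over connected sets finishes the proof. ∎

Exchanging $\sigma$ and $\sigma'$ on finitely many finite components preserves the packing condition and the product of the weights. It also preserves the constraints wherever the two environments agree. This is van den Berg's exchange map [vdB]. Hence, if $f$ depends only on $b^{+2}$ and the environments $\omega,\omega'$ agree on $b^{+m}$, then
$$|\mu_\omega(f)-\mu_{\omega'}(f)|\le Ce^{-m}\|f\|_\infty.\tag{7.2}$$

### 7.3 Proof of Proposition 6.1

Start from $Z(\emptyset,\emptyset)=1$. Add the blocks of $\Delta$ one at a time in lexicographic order, and then do the same for $\Lambda$. Initial segments of $\Lambda$ have connected complement, so every intermediate pair is an environment.

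Adding $b$ to $\Delta$ multiplies $Z$ by the mean of $f_b$. By Lemma 6.2, this mean is $e^{g+O(1)}$, and $f_b\le e^{g+1}$. Adding $b$ to $\Lambda$ multiplies $Z$ by $1/\mathbb P(b\text{ is unflawed})$, which lies in $[1,2]$ by (7.1). In both cases, (7.2) shows that the logarithm of the factor changes by at most $Ce^{-m}$ when the environment is changed outside $b^{+m}$.

Let $m(b)$ be the largest $m$ such that $b^{+m}$ lies in the set being built. At the step of $b$, the environment on $b^{+m(b)}$ is the same as when one builds the cube $b^{+m(b)}$ itself.

Let $g_1$ be the limit, over growing cubes, of the first kind of logarithmic factor at the centre. Let $g_2$ be the second kind at the centre of the largest cube $b^{+m}$ with at most $N$ blocks, and put $g_2=0$ if $N=0$. By symmetry, these numbers do not depend on the phase. Each step differs from $g_1$ or $g_2$ by at most $Ce^{-m(b)}$. These errors sum to $O(|\partial\Delta|+|\partial\Lambda|)$.

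The constants here come only from Lemma 6.2 and (7.2). They do not depend on the constants in the induction hypothesis, provided $\tau$ is large. This closes the induction. ∎

## 8 Proofs of the theorems

**Lemma 8.1.** *Every periodic Gibbs measure $\mu$ is carried by $\bigcup_q\mathcal S_q$.*

*Proof.* Fix a phase $q$ and take $D=100$. Let $F=H$ be a cube of side $t\to\infty$ that is a union of cubes of the grid of mesh $L$.

Modify a packing as follows. Remove the tiles that meet the inner boundary layer of $F$ of thickness $3L$. Around $F$, install fully packed $q$-columns with alternating offsets, followed by an empty buffer. In the modified packing the contour $(F,H)$ occurs.

Only $O_\lambda(t^{d-1})$ cells are affected. So by Lemma 6.3, for each $\beta>0$ the $\mu$-probability that the modified packing has $|U|\ge\beta|F|$ is at most
$$\exp\big(O_\lambda(t^{d-1})-c\tau\beta|F|\big)\longrightarrow0.$$

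The sound neighbourhood of the boundary of an island avoids the emptied layer. So each island is a shell of the original packing. For fixed $m$, (6.1) shows that all but $O_{m,\lambda}(|U|)$ cells of $F$ have their $m$-neighbourhood inside an island. By periodicity, the $m$-neighbourhood of the origin almost surely lies in a shell. This holds for every $m$, and there are only finitely many phases. ∎

*Proof of Theorems 1.1 and 1.2.* By Lemma 7.1 and the exchange map, at most one Gibbs measure is carried by $\mathcal S_q$. If it exists, it is extremal, because conditioning it on a tail event gives another Gibbs measure carried by $\mathcal S_q$.

A periodic Gibbs measure exists, as a limit of measures on tori. By Lemma 8.1, conditioning it gives a Gibbs measure carried by some $\mathcal S_q$. By symmetry, there is such a measure $\mu_q$ for every $q$.

Under $\mu_q$, the probability that a non-$q$-tile is near a given tile position is $O(\lambda^{-c})$. This follows from (7.1) and the bound $1/\lambda$ for each $q$-rod. Together with fact (b), it gives item 2. In particular, the measures $\mu_q$ are distinct, so the events $\mathcal S_q$ are almost surely disjoint under any Gibbs measure. Lemma 8.1 now gives
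$$\mu=\sum_q\mu(\mathcal S_q)\,\mu_q$$
for every periodic Gibbs measure $\mu$. This is Theorem 1.2.

The event $\mathcal S_q$ is invariant under $L\mathbb Z^d$, so $\mu_q$ is periodic. Its translate by $e_i$, or by a vector of $k\mathbb Z^d$, is periodic and extremal, and therefore equals some $\mu_{q'}$. Item 2 forces $q'=q$. This proves item 1.

For item 3, take two independent samples of $\mu_q$ and exchange the components that meet the support of $f$. As in [HP, Theorem 8.2], the covariance is at most twice the probability that one of these components meets the support of $f'$. Apply Lemma 7.1, with $\delta$ so small that $A\le\lambda^\eta$ and $L\le\lambda^{1+\eta}$. ∎

*Proof of Theorem 1.3.* The $q$-columns alone have pressure $k^{-d}\log\lambda+k^{1-d}\log\gamma$. For a large cube $\Lambda$, the quantity $Z(\Lambda,\Lambda^{+2})$ is the ratio of the full partition function to that of the columns, up to a factor of surface order. By Proposition 6.1, the two pressures differ by
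$$\frac{g+O(1)}{A^{d-1}L}=\frac{\alpha}{k^d\lambda}+O(\lambda^{-1-c}).\qquad∎$$

# Part III. Concluding remarks

## 9 Discussion and open questions

**Sharp rates.** The results of [HP] suggest that the density of non-$q$-tiles has order $1/\lambda$, and that the correlation length along the columns has order $\lambda^{1/k}$. Our blocks are too long to prove either statement.

**Non-periodic measures.** Section 8 shows that a Gibbs measure which is not a mixture of the $\mu_q$ must, with positive probability, lack arbitrarily large shells. We do not know whether such measures exist. For $k=d=2$, Hadas and Peled expect that they do not.
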